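\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Grow}{\mathrm{Grow}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}

\title{Online Rounding Schemes for Steiner Forest:\\ A Polylogarithmic Dependence on the Number of Stages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For stochastic set cover and vertex cover, \emph{online rounding} gives approximation ratios that do not deteriorate with the number $k$ of decision stages. Much less is known in network design. The best ratios in terms of $k$ have been $O(k)$ for $k$-stage stochastic Steiner tree, since 2005, and $2^{O(k)}$ for $k$-stage stochastic Steiner forest, since 2015.

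We give an $O(\log^{10}k)$-approximation algorithm for both problems. It runs in polynomial time on an explicit scenario tree of any depth, and it allows inflation factors that depend on the scenario. The algorithm solves a new linear program and rounds it online, losing a polylogarithmic factor in every stage separately. As a consequence, instances with $m$ scenarios and arbitrarily many stages admit a $(\log\log m)^{O(1)}$-approximation. For fixed $k$, our guarantee extends to distributions given by a sampling oracle, up to an arbitrarily small additive error.
\end{abstract}

\section{Introduction}

An \emph{online rounding scheme} receives a fractional solution in installments and must turn each installment into irrevocable integral decisions. Such schemes are a central tool in \emph{multi-stage stochastic optimization}, where information arrives over $k$ stages and postponed purchases become more expensive. The loss of the scheme determines how the approximation ratio depends on $k$. Swamy and Shmoys~\cite{SS} obtained ratios linear in $k$ for several covering problems, and Byrka and Srinivasan~\cite{BSr} removed this dependence for set cover and vertex cover. Online rounding has since been studied in its own right, by Naor, Srinivasan, and Wajc~\cite{NSW} for matchings and by Byrka and Shin~\cite{BSh} for edge cover.

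Connectivity problems have not seen similar progress. In \emph{$k$-stage stochastic Steiner forest}, we buy edges in each stage at their length times the current inflation factor, and we must connect a random set of terminal pairs. In \emph{Steiner tree}, all pairs share a root. For Steiner tree, Gupta, P\'al, Ravi, and Sinha~\cite{GPRS05} gave a $2k$-approximation, and Hayrapetyan, Swamy, and Tardos~\cite{HST} gave an $O(k)$-approximation. For Steiner forest, Gupta and Kumar~\cite{GK15} gave a $2^{O(k)}$-approximation. Tree embeddings~\cite{FRT} give $O(\log n)$ on $n$ points for every $k$, since on a tree the edges can be optimized separately. To our knowledge, no ratio that depends only on $k$ and is sublinear in $k$ was known, even for Steiner tree.

The natural baseline is boosted sampling, in which every stage samples the future and connects the sampled terminals. Its analysis charges a late purchase of the optimum once for each earlier stage. Is a loss of this order inherent in the problem? We show that it is not.

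\begin{theorem}\label{thm:main}
There is a randomized polynomial-time $O(\log^{10}k)$-approximation algorithm for $k$-stage stochastic Steiner forest on an explicit scenario tree, where $k$ is part of the input.
\end{theorem}

The output is always feasible, and the ratio bounds its expected cost. Grouping scenarios by weight yields a guarantee for any number of stages.

\begin{corollary}\label{cor:loglog}
Instances with $m$ scenarios admit a polynomial-time $(\log\log m)^{O(1)}$-approximation.
\end{corollary}

Both results come from an online rounding scheme for an LP that we introduce in Section~\ref{sec:lp}. For every terminal and every distance scale, this LP asks for one unit of flow across an annulus around the terminal. Each flow path must lie within a single stage, but different scales may be served in any temporal order. The optimum of the LP is $O(\log k)\cdot\OPT$.

\begin{theorem}\label{thm:round}
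The annulus LP has a polynomial-time $O(\log^9k)$-competitive online rounding scheme for $k$ stages.
\end{theorem}

The scheme has two parts. The \emph{covering scheme} places a connected piece near each terminal at each scale. The \emph{linking scheme} then joins pieces that are close relative to their sizes. The main obstacle is that one long, late piece may pass many small, early pieces, and it cannot afford to join them all. We therefore let each stage occasionally buy oversized backbones through its own pieces. Along any route where early pieces are dense, these backbones will probably have joined them before the late piece arrives.

Because the rounding is online, it also applies when the distribution can only be sampled.

\begin{theorem}\label{thm:oracle}
Suppose that the scenario tree is given by a sampling oracle and that all inflation factors lie in $[1,\Lambda]$. For every fixed $k$ and every $\eta\in(0,1)$, there is a policy of expected cost $O(\log^{10}k)\cdot\OPT+\eta$ that runs in time polynomial in the size of the metric, $\Lambda$, and $\log(1/\eta)$.
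\end{theorem}

We have not optimized the exponents. We leave open whether a ratio independent of $k$ is possible.

\paragraph{Related Work}
With two stages, constant ratios are known for Steiner tree~\cite{GPRS04,GRS} and Steiner forest~\cite{GK09,GK15}. As in those works, inflation multiplies all edge lengths by the same factor; edge-dependent inflation is hard already for two stages~\cite{GHK}.

Our basic subroutine is the prize-collecting clustering of Bateni, Hajiaghayi, and Marx~\cite{BHM}, which builds on Goemans and Williamson~\cite{GW}. Opening a hub where enough mass accumulates is familiar from facility location~\cite{GMM,Mey}. Joining objects that are close relative to the smaller one resembles the online algorithm of Berman and Coulston~\cite{BC}, and geometric random radii go back to Linial and Saks~\cite{LS}. The sampling argument for Theorem~\ref{thm:oracle} adapts an idea of Charikar, Chekuri, and P\'al~\cite{CCP}.

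\section{Preliminaries}

Let $(V,d)$ be a finite metric space; for a graph, take its shortest-path metric. Any two points span an edge $e$ whose cost $c(e)$ is their distance. We write $c(H)$ for the total cost of a graph $H$, and $c(x)=\sum_e c(e)x_e$. The closed ball of radius $\rho$ around $u$ is $B(u,\rho)$. The distance between two graphs is the least distance between their vertices. Logarithms are binary, and $k\ge2$.

A \emph{scenario tree} is a rooted tree with at most $k$ nodes on each root-to-leaf path. Each node $v$ has a weight $w_v>0$, namely its probability times its inflation factor, and a set $D_v$ of pairs of distinct points. Nodes with $D_v\ne\emptyset$ are \emph{scenarios}. A solution chooses an edge set $F_v$ for each node, so that the edges chosen at $v$ and its ancestors connect every pair in $D_v$. The minimum of $\sum_v w_vc(F_v)$ is $\OPT$.

A \emph{piece} is a connected graph $K$, possibly a single vertex, together with a \emph{reach} $r(K)>0$ such that $c(K)\le r(K)$. In particular, its diameter is at most its reach. For a family $\calK$ of pieces, $r(\calK)$ is their total reach.

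\begin{lemma}[Prize-collecting clustering~\cite{BHM}]\label{lem:pc}
Given a graph $G$ with nonnegative edge costs and vertex potentials $\phi\ge0$, we can find in polynomial time a spanning forest $Z$ with $c(Z)\le2\phi(V(G))$ and the following property. For every connected subgraph $H$, some component $T$ of $Z$ satisfies $\phi(V(H)\setminus V(T))\le c(H)$.
\end{lemma}
\begin{proof}
We recall the algorithm and verify the last property in the form we need. Start with singleton clusters and zero duals. A cluster $S$ is active while $\sum_{S'\subseteq S}y_{S'}<\phi(S)$. Raise the duals of all active clusters at equal rates. When the duals of the clusters crossed by an edge sum to its cost, add the edge to $Z$ and merge the two clusters. Stop when no cluster is active, and call any cluster formed during the run \emph{dead} if $\sum_{S'\subseteq S}y_{S'}=\phi(S)$. Finally, as long as exactly one edge of $Z$ leaves some dead cluster, delete that edge. The bound on $c(Z)$ is proved in~\cite{BHM}.

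Call a dead cluster \emph{bad} if it meets $V(H)$ without containing it. Inside a maximal bad cluster $S$, the clusters that miss $V(H)$ have total dual at most $\phi(S\setminus V(H))$. The others thus have total dual at least $\phi(S\cap V(H))$, and $H$ crosses each of them. Hence the vertices of $H$ in bad clusters have total potential at most $c(H)$.

Any two remaining vertices of $H$ share a final cluster, because final clusters are dead. If an edge of the path between them were deleted, the dead cluster responsible for the first such deletion would contain exactly one of the two. That cluster would be bad, a contradiction.
\end{proof}

We use Lemma~\ref{lem:pc} in two ways. For potentials $\phi$ on the metric space, let $\Grow(\phi)$ be the family of components of $Z$ that have positive potential. The reach of each is its cost plus its potential. The next lemma is immediate.

\begin{lemma}[Growing]\label{lem:grow}
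We have $r(\Grow(\phi))\le3\sum_p\phi(p)$. If $H$ is connected and $\phi(V(H))>c(H)$, then some piece of $\Grow(\phi)$ meets $H$ and has reach at least $\phi(V(H))-c(H)$.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Given a family $\calA$ of pieces and $a\ge1$, we can partition $\calA$ into \emph{groups} and make every group connected, using extra edges of total cost at most $4a\,r(\calA)$, so that the following hold.
\begin{enumerate}[(a)]
\item If $d(A,A')\le\min\{r(A),r(A')\}$, then $A$ and $A'$ are in the same group.
\item Let $H$ be connected and $\calA'\subseteq\calA$. Suppose that each $A\in\calA'$ has a number $\delta_A\le r(A)$ with $d(A,H)\le a\delta_A$. Then
\[
\sum_{A\in\calA'}\delta_A\le 2\max_{\text{groups }G}\ \sum_{A\in\calA'\cap G}\delta_A+\frac{c(H)}{a}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Give the edges of all pieces cost zero, put potential $2a\,r(A)$ on one vertex of each $A$, and apply Lemma~\ref{lem:pc}. The groups are given by the components of $Z\cup\bigcup_{A}A$.

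For (a), join $A$ and $A'$ by a shortest edge. The resulting graph costs less than the potential of either piece, so both potentials lie in one component of $Z$.

For (b), join each $A\in\calA'$ to $H$ by a shortest edge. The resulting graph costs at most $c(H)+a\sum_{\calA'}\delta_A$. So some group $G$ satisfies $2a\sum_{\calA'\setminus G}\delta_A\le c(H)+a\sum_{\calA'}\delta_A$, which rearranges to the claim.
\end{proof}

\section{The Annulus LP}\label{sec:lp}

Let $\delta_0$ be the largest power of two that is at most $1/64$ of the smallest distance in $V$. The \emph{scales} are the powers of two in $[\delta_0,4\operatorname{diam}(V)]$. For each $p\in V$ and each scale $\delta$, attach to $p$ a pendant point at distance $3\delta$, and call the resulting metric space $V^+$. Mapping pendant points back to their base points increases no distance.

For nonnegative capacities $x$ on the edges of $V^+$, a point $u\in V$, and a scale $\rho\le\operatorname{diam}(V)$, define
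\[
y(x;u,\rho):=\min\bigl\{1,\ \text{maximum flow in $x$ from $B(u,\rho)$ to $V^+\setminus B(u,2\rho)$}\bigr\}.
\]
Vectors $x^1,\dots,x^t$ \emph{serve} a pair $\{u,u'\}$ if
\[
\sum_{s\le t}y(x^s;u,\rho)\ge1\quad\text{and}\quad\sum_{s\le t}y(x^s;u',\rho)\ge1\qquad\text{for every scale }\rho\le d(u,u').
\]
The \emph{annulus LP} minimizes $\sum_vw_vc(x^v)$, subject to the vectors on the path from the root to $v$ serving every pair in $D_v$, for each $v$. With flow variables it has polynomial size. We denote its optimum by $\LP$.

In the online model, an oblivious adversary reveals $x^1,\dots,x^k$ one at a time. Upon seeing $x^t$, a rounding scheme buys a set $F^t$ of edges of $V$. From then on, the purchased edges must connect every pair served by $x^1,\dots,x^t$. The scheme is \emph{$\alpha$-competitive} if $\E[c(F^t)]\le\alpha\,c(x^t)$ for every $t$.

Let $J:=\lceil\log(8k)\rceil$.

\begin{lemma}\label{lem:lp}
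$\LP\le 32(J+1)\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $(F_v)$ be optimal. A \emph{request} consists of a node $z$, a pair in $D_z$, an endpoint $u$ of that pair, and a scale $\rho$ that is at most the distance of the pair. For each request, fix a simple path from $u$ to its partner among the edges bought at $z$ and its ancestors. Assign each of its edges to one such node that bought it. Let $P$ be the shortest prefix of the path with $c(P)\ge\rho$, and define the \emph{share} of node $v$ by
\[
a_v:=\min\{1,\ c(\text{edges of $P$ assigned to }v)/\rho\}.
\]
The shares of a request sum to at least $1$.

Fix $v$ and $j\in\{0,\dots,J\}$, and scan the requests with $a_v\ge2^{-j}$ in nonincreasing order of $\rho$. If no piece made so far for $(v,j)$ meets $B(u,\rho)$, make a new piece of reach $\rho$, namely $P$ without its last edge. Charge $\rho$ to the edges of $P$ assigned to $v$, at most $2^j$ per unit of cost. The tail of each charged edge lies on the new piece. A later request whose prefix traverses that edge in the same direction has this tail in its own ball, so it makes no piece. Each edge is therefore charged at most twice, and the total reach is at most $2^{j+1}c(F_v)$.

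Add to each piece $K$ a pendant edge of length $3r(K)$. It now costs at most $4r(K)$. For every scanned request, some piece now contains a path from $B(u,\rho)$ to the outside of $B(u,2\rho)$. Let $x^v$ be the sum of the incidence vectors of all pieces made for $v$, where those made for $(v,j)$ have coefficient $4\cdot2^{-j}$. Then $c(x^v)\le32(J+1)c(F_v)$, and $y(x^v;u,\rho)\ge\min\{1,2a_v\}$ whenever $a_v\ge2^{-J}$. The smaller shares of a request sum to at most $1/8$, so $x$ is feasible.
\end{proof}

\section{The Covering Scheme}\label{sec:cover}

In this section we work in $V^+$, and we abbreviate $y^s(u,\rho):=y(x^s;u,\rho)$.

\begin{proposition}\label{prop:cover}
There is an online scheme that outputs in stage $t$ a family $\calK_t$ of pieces with $\E[r(\calK_t)]=O(\log^2k)\,c(x^t)$ and the following property. Whenever $\sum_{s\le t}y^s(u,\rho)\ge1$, some piece of $\calK_1\cup\dots\cup\calK_t$ has reach at least $\rho$ and lies within distance $30\rho$ of $u$.
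\end{proposition}

We first process a single vector. A \emph{hub} $h$ consists of a center and a radius $r(h)$. Distances to a hub are measured to its center. A set $\calC$ of hubs, with total radius $r(\calC)$, is a \emph{chain for $(u,\rho)$} if:
\begin{enumerate}[(C1)]
\item its centers lie in $B(u,10\rho)$, its radii are at most $4\rho$, and $\rho/64\le r(\calC)\le8\rho$;
\item there is a connected graph $H_\calC$ on exactly its centers with $c(H_\calC)\le50\rho$;
\item for every point $p$ and every $\delta>0$, its hubs of radius at most $\delta$ centered in $B(p,\delta)$ have total radius at most $8\delta$.
\end{enumerate}

\begin{lemma}\label{lem:hubs}
Given $x$, we can compute in polynomial time a set of hubs of total radius $O(c(x))$ that contains a chain for every $(u,\rho)$ with $y(x;u,\rho)=1$.
\end{lemma}
\begin{proof}
For each edge $e$, each endpoint of $e$, and each scale $\delta<2c(e)$, place at that endpoint a \emph{token} of size $\delta$ and mass $x_e\delta$. The total mass is at most $8c(x)$.

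Process the scales $\delta$ in increasing order. A token is \emph{free} if it has size at most $\delta$ and has not been absorbed. While some ball $B(p,\delta)$ contains free mass at least $\delta/16$, open a hub with center $p$ and radius $\delta$. The hub absorbs the free tokens in that ball and places its own token, of size $2\delta$ and mass $\delta/32$, at $p$. Each hub lowers the unabsorbed mass by at least $\delta/32$, so the total radius is at most $256c(x)$. Moreover,
\begin{equation}\label{eq:free}
\text{at the end of scale $\delta$, every ball of radius $\delta$ has free mass less than $\delta/16$.}
\end{equation}

Fix $(u,\rho)$ and consider the end of scale $4\rho$. If some hub centered in $B(u,10\rho)$ has radius in $[\rho/64,4\rho]$, it is a chain by itself. Suppose that there is no such hub.

From an absorbed token, pass to the hub that absorbed it, then to the hub that absorbed that hub's token, and so on. We end at a \emph{top hub} $h$ whose token is unabsorbed. The radii at least double along the way, so the original token has size at most $r(h)$ and lies within $2r(h)$ of $h$. If the token lies in $B(u,2\rho)$, our assumption therefore gives $r(h)<\rho/64$ and $d(u,h)\le3\rho$.

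By~\eqref{eq:free} for $B(u,4\rho)$, these top hubs have total radius at most $8\rho$. This also proves (C3) for them when $\delta>\rho$. For $\delta_0\le\delta\le\rho$, apply~\eqref{eq:free} at the scale in $[2\delta,4\delta)$. For $\delta<\delta_0$, there is nothing to prove.

Decompose a unit flow into simple paths that start in $B(u,\rho)$ and end upon first leaving $B(u,2\rho)$. Associate with an edge $e$ of such a path its token at the tail whose size is the smallest scale at least $\min\{c(e),\rho\}$. The free mass in $B(u,2\rho)$ is less than $\rho/4$. By averaging, on some path the unabsorbed associated tokens have total size less than $\rho/4$, so their edges have total cost less than $\rho/4$. Every other edge of this path has cost at most $r(h)$, where $h$ is the top hub of its token. Both of its endpoints are then within $3r(h)$ of $h$.

Let $h_1$ be the top hub of the first absorbed edge. Given $h_i$, move to the last edge whose top hub is $h_i$, and let $h_{i+1}$ be the top hub of the next absorbed edge. The hubs $\calC=\{h_1,h_2,\dots\}$ are distinct. The walk from the start of the path, through their centers, to the end of the path has length at most $6r(\calC)+\rho/4$. This is at most $50\rho$, giving (C2). It is also at least $\rho$, giving $r(\calC)\ge\rho/8$.
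\end{proof}

For a set $\calH$ of hubs, let $\Grow(\calH)$ denote $\Grow(\phi)$, where each $h\in\calH$ adds $2^{13}r(h)$ to the potential of its center. Lemma~\ref{lem:grow} applied to $H_\calC$ shows the following for every chain $\calC$ for $(u,\rho)$:
\begin{equation}\label{eq:chain}
r(\calC\cap\calH)\ge\rho/128\ \Longrightarrow\ \text{some piece of $\Grow(\calH)$ has reach at least $\rho$ and meets $B(u,10\rho)$.}
\end{equation}

\paragraph{Scheme Description}
Let $n_0:=k(J+1)$, $N:=2^{18}n_0$, $q:=1/(k(2N+1))$, and $\lambda:=\lceil6\ln(1/q)\rceil=O(\log k)$. Stage $t$ has two steps.

\emph{Sampling.} For $j=0,\dots,J$, let $\calH_{t,j}$ be the hubs obtained from $2^jx^t$ by Lemma~\ref{lem:hubs}. Glue the pieces of $\Grow(\calH_{t,j})$ by Lemma~\ref{lem:glue} with $a=20$. Regard each group $G$ as one piece, whose reach is the total reach of its members plus the cost of its extra edges. These groups form the \emph{family} $(t,j)$. \emph{Select} this family independently with probability $\min\{1,\lambda2^{-j}\}$, and in that case output its groups.

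\emph{Repair.} Consider a hub $h\in\calH_{t,J}$ and a scale $\delta$. We say that $h$ \emph{sees} a group $G$, from any family of stages $1,\dots,t$, \emph{by scale $\delta$} if there are a member $A$ of $G$ and a scale $\delta'\le\delta$ with
\begin{equation}\label{eq:see}
r(h)\le4\delta',\qquad r(A)\ge\delta',\qquad d(h,A)\le20\delta'.
\end{equation}
Let $\calP(h,\delta)$ be the set of groups that $h$ sees by scale $\delta$ and that have reach at least $\delta$. The pair $(h,\delta)$ \emph{fails} if no family with a group in $\calP(h,\delta)$ was selected. It is \emph{admissible} if its probability of failing is at most $q$ and $h$ sees at most $N$ groups by scale $\delta$. Admissibility does not depend on the random choices. \emph{Flag} $h$ if some admissible pair $(h,\delta)$ fails. Output $\Grow$ of the set of flagged hubs.

\paragraph{Analysis}
The cap $N$ lets us take a union bound over all scales, however many there are. The next lemma shows that the cap discards little.

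\begin{lemma}\label{lem:congest}
If $\calC\subseteq\calH_{t,J}$ is a chain for $(u,\rho)$, then its hubs that see more than $N$ groups by scale $\rho$ have total radius at most $\rho/128$.
\end{lemma}
\begin{proof}
Fix a family. For each of its groups $G$, let $\calC_G$ be the set of hubs of $\calC$ that see $G$ by scale $\rho$. Call a member $A$ of $G$ \emph{relevant} if it satisfies~\eqref{eq:see} for some $h\in\calC$ and $\delta'\le\rho$. Put $\delta_A:=\min\{r(A),\rho\}$, so that $d(A,H_\calC)\le20\delta_A$.

The hubs of $\calC$ for which $A$ satisfies~\eqref{eq:see} have total radius at most $168\delta_A$. If $r(A)>\rho$, this follows from (C1). Otherwise they have radius at most $4\delta_A$ and lie in a ball of radius $21\delta_A$, so it follows from (C3).

Choose relevant members of $G$ until the sum $s_G$ of their numbers $\delta_A$ reaches $\rho$ or none is left. Then $s_G\le2\rho$, and in either case $r(\calC_G)\le168s_G$. Lemma~\ref{lem:glue}(b), applied to all chosen members and $H_\calC$, gives $\sum_Gs_G\le4\rho+50\rho/20$. Hence $\sum_Gr(\calC_G)\le2^{11}\rho$. There are at most $n_0$ families, so the hubs in question have total radius at most $2^{11}n_0\rho/N=\rho/128$.
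\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Family $(t,j)$ has total reach $O(2^jc(x^t))$, so sampling contributes $O(\lambda J)c(x^t)$ in expectation. Fix $h\in\calH_{t,J}$. As $\delta$ grows, each group enters $\calP(h,\delta)$ at most once and leaves it at most once. The admissible pairs $(h,\delta)$ thus yield at most $2N+1$ different sets $\calP(h,\delta)$. So $h$ is flagged with probability at most $(2N+1)q=1/k$, and repair contributes $O(2^Jc(x^t)/k)=O(c(x^t))$.

Now suppose that $\sum_{s\le\tau}y^s(u,\rho)\ge1$. The stages $t\le\tau$ with $\sum_{s\le t}y^s(u,\rho)\ge1/2$ together contribute at least $1/2$. Fix one of them with $y^t(u,\rho)\ge1/(2k)$. Then $\calH_{t,J}$ contains a chain $\calC$ for $(u,\rho)$.

For each $s\le t$ with $y^s(u,\rho)\ge2^{-J}$, let $j(s)$ be the least $j\ge0$ with $2^{-j}\le y^s(u,\rho)$. Then $\sum_s2^{-j(s)}\ge\frac12(\frac12-\frac18)=\frac3{16}$. By Lemma~\ref{lem:hubs} and~\eqref{eq:chain}, some group of family $(s,j(s))$ has a member of reach at least $\rho$ that meets $B(u,10\rho)$. This group belongs to $\calP(h,\rho)$ for every $h\in\calC$. Consequently, each pair $(h,\rho)$ with $h\in\calC$ fails with probability at most $\exp(-3\lambda/16)\le q$.

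If one of these pairs does not fail, then a selected group of reach at least $\rho$ lies within $20\rho$ of $h$, and hence within $30\rho$ of $u$. If all of them fail, then every hub of $\calC$ that sees at most $N$ groups by scale $\rho$ is flagged. By (C1) and Lemma~\ref{lem:congest}, these hubs have total radius at least $\rho/128$. By~\eqref{eq:chain}, the repair step outputs the required piece.
\end{proof}

\section{The Linking Scheme}\label{sec:link}

We now regard the pieces as the input, fixed by an oblivious adversary.

\begin{proposition}\label{prop:link}
Suppose that families $\calK_1,\dots,\calK_k$ of pieces arrive online. There is a scheme that buys in stage $t$ edges of expected cost $O(\log^7k)\,r(\calK_t)$ and maintains the following. Every piece received so far is bought, and any two such pieces with $d(K,K')\le\min\{r(K),r(K')\}$ are connected.
\end{proposition}

\paragraph{Scheme Description}
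Let $L$ be the least power of two with $L\ge32\log(2k)$. Put $M:=32L$ and $\Gamma:=256L^2$. Note that $k\Gamma2^{-L}\le1$ and $2^{-(L/2-1)}\le1/k$. Throughout this section, we round every reach up to a power of two, and we fix one vertex of each piece as its \emph{head}.

In stage $s$, we construct families $\calF_{s,0},\dots,\calF_{s,L}$ deterministically. Let $\calF_{s,0}:=\calK_s$. For $j\ge1$, let $\calF_{s,j}:=\Grow(\phi_{s,j})$, where each piece $K\in\calF_{s,i}$ with $i<j$ adds
\begin{equation}\label{eq:pot}
\frac{2^{j-i}}{6L}\,r(K)
\end{equation}
to the potential $\phi_{s,j}$ of its head. The pieces of these families are the backbones mentioned in the introduction. Glue each family by Lemma~\ref{lem:glue} with $a=L$.

Order all families by stage, and within a stage by \emph{decreasing} $j$. Each family $f=\calF_{s,j}$ is \emph{selected} with probability $p_f:=2^{-j}$. It also draws a radius $R_f:=1+2\gamma_f\le L-1$, where $\gamma_f\in\{0,\dots,L/2-1\}$ satisfies $\Pr[\gamma_f\ge g]=2^{-g}$ on this range. All these choices are independent. When a selected family $f$ is reached in the order, we do the following.
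\begin{enumerate}
\item Buy its pieces and its gluing edges.
\item For each $K\in f$, look for a piece $K'$ in $f$ or in an earlier selected family with $r(K')\ge Mr(K)$ and $d(K,K')\le4Lr(K)$. If there is one, buy a shortest edge between $K$ and one such piece.
\item For each $Q\in f$, let $N(Q)$ be the set of pieces $K$ of earlier selected families with
\[
d(Q,K)\le R_f\min\{r(Q),r(K)\}.
\]
For each component of the graph bought before $f$ that contains a piece of $N(Q)$, buy a shortest edge from $Q$ to that component.
\end{enumerate}

\paragraph{Analysis}
By Lemma~\ref{lem:glue}(a) and Step~3, the scheme maintains the invariant
\begin{equation}\label{eq:inv}
\text{any two selected pieces with $d(K,K')\le\min\{r(K),r(K')\}$ are connected.}
\end{equation}
Since $\calF_{s,0}$ is always selected, the scheme is feasible.

Lemma~\ref{lem:grow} and~\eqref{eq:pot}, with a factor $2$ for rounding, give $2^{-j}r(\calF_{s,j})\le\frac1L\sum_{i<j}2^{-i}r(\calF_{s,i})$. Therefore
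\begin{equation}\label{eq:reach}
\sum_{j}2^{-j}r(\calF_{s,j})\le(1+1/L)^Lr(\calF_{s,0})\le3r(\calF_{s,0}).
\end{equation}
Steps~1 and~2 cost $O(L)\,r(f)$. It thus suffices to prove the following key lemma.

\begin{lemma}\label{lem:key}
For any piece $Q$ of any family $f^*$, conditioned on $f^*$ being selected, the expected cost of Step~3 for $Q$ is $O(L^7)\,r(Q)$.
\end{lemma}

Fix $Q$, put $\rho:=r(Q)$, and condition also on $\gamma_{f^*}=g$. Write $R:=1+2g$. From here on, all families are understood to precede $f^*$. Their random choices are unaffected by the conditioning.

Let $\calN$ be the set of all their pieces $K$, selected or not, with $d(Q,K)\le R\min\{\rho,r(K)\}$. In each group that meets $\calN$, fix a \emph{representative}: a member in $\calN$ of maximum reach. The representatives do not depend on the random choices of these families. For a representative $K$ in family $f$, write $p(K):=p_f$.

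A selected piece $K$ is \emph{dominated} if, in the graph bought before $f^*$, it is connected to a selected piece $K'$ with $r(K')\ge Mr(K)$ and $d(K,K')\le4Lr(K)$. Put $T:=4L\rho$.

\begin{lemma}\label{lem:undom}
Step~3 for $Q$ costs at most $O(L\log L)\rho+L\sum_Kr(K)$, where the sum ranges over the selected, undominated representatives of reach less than $T$.
\end{lemma}
\begin{proof}
In each component to be joined, take a piece $K\in N(Q)$ of maximum reach. Since groups are connected, we may take $K$ to be a representative. The component costs at most $L\min\{\rho,r(K)\}$.

Any two pieces of $N(Q)$ with reach at least $T$ are within distance $(2L+1)\rho\le T$. By~\eqref{eq:inv}, they account for only one component.

Suppose that $K$ has reach $\delta<T$ and is dominated by $K'$. Then $d(Q,K')\le6L\delta$. If $\delta\le\rho/(8L)$, this puts $K'$ in $N(Q)$, contrary to the choice of $K$. So $\delta>\rho/(8L)$, which leaves $O(\log L)$ values of $\delta$. For each value, any two such pieces $K'$ are within distance $12L\delta+\rho\le M\delta$. By~\eqref{eq:inv}, each value accounts for only one component.
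\end{proof}

From now on, we only consider representatives of reach less than $T$. Traverse $Q$ by a walk of length at most $2\rho$, and give each vertex a \emph{position} in $[0,T)$, namely the length walked until its first visit. A \emph{window} is a dyadic subinterval $I$ of $[0,T)$. The vertices with positions in $I$, joined in order, form a path $H_I$ with $c(H_I)\le|I|$. For a representative $K$, fix a vertex of $Q$ closest to $K$. Let $I(K)$ be the window of length $r(K)$ that contains the position of this vertex.

The representatives of one family lie in distinct groups. Lemma~\ref{lem:glue}(b), applied to $H_I$ with $\delta_K=r(K)$, thus shows that for every family $f$ and every window $I$,
\begin{equation}\label{eq:sparse}
\sum_{\text{representatives }K\in f:\ I(K)\subseteq I}r(K)\le3|I|.
\end{equation}
Let $U(I)$ be the number of selected, undominated representatives with $I(K)=I$. We must bound $\sum_I|I|\E[U(I)]$. As $\sum_fp_f\le2k$, inequality~\eqref{eq:sparse} gives the crude bound
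\begin{equation}\label{eq:crude}
\sum_{\text{representatives }K}p(K)r(K)\le6kT.
\end{equation}
We improve it in two steps. The first limits crowding within a single scale.

\begin{lemma}\label{lem:crowd}
$\E[U(I)]\le3\Gamma+3$ for every window $I$.
\end{lemma}
\begin{proof}
By~\eqref{eq:sparse}, each family has at most three representatives with window $I$. The families $\calF_{s,i}$ with $i+\log\Gamma>L$ have total selection probability at most $k\Gamma2^{-L}\le1$, so they contribute at most $3$.

Let $f_1,f_2,\dots$ be, in order, the other families that have a representative with window $I$. For $f_l=\calF_{s,i}$, let $f_l^+:=\calF_{s,i+\log\Gamma}$. This family precedes $f_l$. By~\eqref{eq:pot}, it has a piece of reach at least $M|I|$ through the head of that representative. This piece is within $4L|I|$ of every representative with window $I$. So if $f_l^+$ is selected, Step~2 dominates all such representatives in later selected families.

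Hence $f_m$ contributes only if it is selected and none of the distinct, earlier families $f_1^+,\dots,f_{m-1}^+$ is. The total contribution is at most
\[
3\sum_mp_{f_m}\prod_{l<m}\Bigl(1-\frac{p_{f_l}}{\Gamma}\Bigr)\le3\Gamma.\qedhere
\]
\end{proof}

The second step shows that dense small pieces protect the larger pieces near them. Define
\[
S(I):=\frac1{|I|}\sum_{K:\ I(K)\subseteq I,\ r(K)\le|I|/L}p(K)r(K),
\qquad
\theta_g:=2L\bigl(1+2\Gamma(1+2^{g+1}L)\bigr)=O(2^gL^4),
\]
where the sum ranges over representatives.

\begin{lemma}\label{lem:guard}
Suppose that $g<L/2-1$ and $S(I)\ge\theta_g$. Then a representative $K$ with $I(K)=I$, conditioned on being selected, is undominated with probability at most $1/k$.
\end{lemma}
\begin{proof}
Let $\delta:=|I|$. Write $S(I)=\sum_fp_fb_f$, where $b_f\delta$ is the total reach of the representatives of $f$ counted in $S(I)$. By~\eqref{eq:sparse}, $b_f\le3$. Call a family a \emph{guard} if it has a piece of reach at least $M\delta$ within distance $\delta$ of $H_I$. We first find many guards.

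Consider $f=\calF_{s,i}$ with $b_f>0$. Join $H_I$ by an edge to the head of each counted representative $A\in f$. Each such edge costs at most $Lr(A)\le\delta$. We obtain a connected graph $H$ with $c(H)\le4L\delta$, all of whose vertices are within $\delta$ of $H_I$.

Let $j$ be the least integer with $2^{j-i}b_f\ge\Gamma$. Then $j>i$ and $2^{-j}\ge p_fb_f/(2\Gamma)$. If $j\le L$, then $\phi_{s,j}(V(H))\ge\Gamma\delta/(6L)\ge36L\delta$. By Lemma~\ref{lem:grow}, $\calF_{s,j}$ is then a guard, and it precedes $f$. If $j>L$, then $p_fb_f<\Gamma2^{-L}$.

Apply this in each stage to the family that maximizes $p_fb_f$. These maxima sum to at least $S(I)/(2L)$, and the stages with $j>L$ contribute at most $k\Gamma2^{-L}\le1$ to that sum. So the guards other than the family of $K$ have total selection probability at least
\[
\frac{S(I)/(2L)-1}{2\Gamma}-1\ \ge\ 2^{g+1}L.
\]

Suppose that one of these guards $f'$ is selected and has $\gamma_{f'}\ge g+1$. Its piece $K'$ satisfies $d(K,K')\le(R+2)\delta\le R_{f'}\delta$. If $f'$ comes after the family of $K$, then Step~3 connects $K'$ to $K$. If it comes before, then Step~2 applies to $K$. Either way, $K$ is dominated. These events are independent over the guards, and their probabilities sum to at least $L$. The probability that none occurs is at most $\exp(-L)\le1/k$.
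\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $X:=\sum_I|I|U(I)$, the sum appearing in Lemma~\ref{lem:undom}. First suppose that $g<L/2-1$. By Lemma~\ref{lem:guard} and~\eqref{eq:crude}, the windows with $S(I)\ge\theta_g$ contribute at most $6T$ to $\E[X]$.

Each other window is contained in a maximal window $I_0$ with $S(I_0)<\theta_g$, and these maximal windows are disjoint. The subwindows of $I_0$ of length at most $|I_0|/L$ contribute at most $S(I_0)|I_0|\le\theta_g|I_0|$. The longer subwindows form $\log L$ levels, and by Lemma~\ref{lem:crowd} each level contributes $O(L^2)|I_0|$. Altogether, $\E[X]=O(2^gL^4)T$.

The value $g=L/2-1$ has probability at most $1/k$, and for it~\eqref{eq:crude} gives $\E[X]\le6kT$. Each of the fewer than $L$ other values has probability at most $2^{-g}$. Averaging over $g$ gives $\E[X]=O(L^5)T=O(L^6)\rho$. Lemma~\ref{lem:undom} now gives the bound $O(L^7)\rho$.
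\end{proof}

Together with~\eqref{eq:reach}, this proves Proposition~\ref{prop:link}.

\section{Multi-Stage Stochastic Steiner Forest}

We are ready to combine the two schemes.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Run the covering scheme. Map its pieces from $V^+$ to $V$, multiply their reaches by $128$, and pass them to the linking scheme, which uses independent randomness. By Propositions~\ref{prop:cover} and~\ref{prop:link}, stage $t$ costs $O(\log^9k)\,c(x^t)$ in expectation.

Suppose that $\{u,u'\}$ is served. For each scale $\rho\le d(u,u')$, there is a piece $K_\rho$ of reach at least $128\rho$ within $30\rho$ of $u$. There is a similar piece $K'_\rho$ for $u'$. By the choice of $\delta_0$, the piece $K_{\delta_0}$ contains $u$ and the piece $K'_{\delta_0}$ contains $u'$. Since $d(K_\rho,K_{2\rho})\le90\rho$, consecutive pieces for $u$ are connected, and likewise for $u'$. For the largest scale $\rho\le d(u,u')$ we have $d(K_\rho,K'_\rho)\le62\rho$, so these two pieces are connected as well.
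\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Solve the annulus LP. Run the rounding scheme down the scenario tree, with each child continuing from the state of its parent. The result is feasible, and $\E[c(F_v)]=O(\log^9k)\,c(x^v)$ at every node. The theorem follows from Lemma~\ref{lem:lp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loglog}]
We may assume that $m\ge4$. Round the weights up to powers of two. Whenever a node weighs at least as much as its parent, merge it into the parent, which inherits its pairs and children. Merging does not increase the optimum, because the parent can make the node's purchases. Solutions of the merged instance remain feasible for the original one. Weights now at least halve along each edge of the tree.

For each integer $i$, form an instance from the scenarios of weight in $[m^i,m^{i+1})$ and their ancestors of weight less than $m^{i+2}$. Keep only the pairs of these scenarios. This instance is a forest of depth $O(\log m)$. We solve each of its trees by Theorem~\ref{thm:main} and take the union over all $i$.

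To bound the sum of the optima, let every retained node buy what it buys in an optimal solution. Let every scenario also buy the edges of its discarded ancestors. A node $v$ is retained in at most two instances. Its edges are bought again by at most $m$ scenarios, each of weight at most $w_v/m$. So the optima sum to $O(\OPT)$.
\end{proof}

In the oracle model, the scenario tree is finite but may be exponentially large. At a node $v$ we learn $D_v$ and the inflation factor $\sigma_v\in[1,\Lambda]$, and the oracle returns independent random children of any node we have seen. Lemma~\ref{lem:lp} still holds, so it remains to produce a good fractional solution online.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
For a vector $y$ indexed by the pairs $(u,\rho)$, with entries in $[0,1]$, let $\psi(y)$ be the least $c(x)$ such that $y(x;u,\rho)\ge y_{u,\rho}$ for all $(u,\rho)$. The function $\psi$ is monotone and subadditive, and $\psi(y)\le\|y\|_\infty\psi(\mathbf1)$.

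Below a node $v$, sample a tree in which every non-leaf node has $\nu$ independent children, each given conditional probability $1/\nu$. Let $\widehat W_v(Y)$ be the optimum of the annulus LP on this tree when each constraint for $(u,\rho)$ is credited with $Y_{u,\rho}$. Let $W_v(Y):=\E[\widehat W_v(Y)]$. Restricting an optimal LP solution to the sampled nodes shows that $W_{\mathrm{root}}(0)\le\LP$.

Our policy reaches $v$ with the sum $Y$ of its earlier vectors. It samples a fresh tree and solves this LP. It takes the optimal vector $\hat y$ at $v$ and passes a corresponding $x$ of cost $\psi(\hat y)$ to the rounding scheme. All pairs are then served.

For a sampled child $z$, put $\Delta_z(y):=\widehat W_z(Y)-\widehat W_z(Y+y)$. Since $z$ could buy $y$ itself, $0\le\Delta_z(y)\le\Lambda\psi(y)$. For the same reason, $\Delta_z$ is $\Lambda\psi(\mathbf1)$-Lipschitz in the maximum norm. Define
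\[
\xi:=\sup_y\Bigl(\frac1\nu\sum_z\Delta_z(y)-\E[\Delta_z(y)]-\frac{\psi(y)}2\Bigr)^+\le\Lambda\psi(\mathbf1).
\]
For a fixed $y$, Hoeffding's inequality shows that the term in parentheses is positive with probability at most $\exp(-\nu/(2\Lambda^2))$. Given $\eta'>0$, take a union bound over a grid of mesh $\eta'/(4\Lambda\psi(\mathbf1))$, and round each $y$ down to the grid. This gives $\E[\xi]\le\eta'$ for some $\nu$ polynomial in the size of the metric, $\Lambda$, and $\log(1/\eta')$.

We have
\[
\widehat W_v(Y)=\sigma_v\psi(\hat y)+\frac1\nu\sum_z\bigl(\widehat W_z(Y)-\Delta_z(\hat y)\bigr).
\]
Taking expectations and using $\sigma_v\ge1$, we obtain
\[
W_v(Y)\ge\E\Bigl[\tfrac12\sigma_v\psi(\hat y)+W_{z'}(Y+\hat y)\Bigr]-\eta',
\]
where $z'$ is an independent random child of $v$. At a leaf, $W_v(Y)=\sigma_v\psi(\hat y)$. Summing over the stages, the expected fractional cost of the policy is at most $2\LP+2k\eta'$. Theorem~\ref{thm:round} and Lemma~\ref{lem:lp}, with a sufficiently small $\eta'=\eta/\mathrm{poly}(k)$, give the cost bound. Each sampled tree has $O(\nu^k)$ nodes, which is polynomial for fixed $k$.
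\end{proof}

\end{document}
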